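\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\ZZ}{\mathbf Z}\newcommand{\QQ}{\mathbf Q}\newcommand{\RR}{\mathbf R}
\newcommand{\AAA}{\mathbf A}\newcommand{\PP}{\mathbf P}\newcommand{\LL}{\mathbf L}
\newcommand{\cO}{\mathcal O}\newcommand{\cU}{\mathcal U}
\newcommand{\fra}{\mathfrak a}\newcommand{\frb}{\mathfrak b}\newcommand{\frq}{\mathfrak q}
\newcommand{\frp}{\mathfrak p}\newcommand{\frm}{\mathfrak m}\newcommand{\frS}{\mathfrak S}
\newcommand{\eps}{\varepsilon}\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\lct}{lct}\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\mult}{mult}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\trdeg}{trdeg}\DeclareMathOperator{\ratrk}{ratrk}
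\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}

\begin{document}
\title[Jumping numbers in mixed characteristic]{Valuations computing asymptotic jumping numbers in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jonsson and Musta\c t\u a conjectured that a valuation computing a jumping number of a graded sequence of ideals is Abhyankar. This is now known for schemes over $\QQ$. We prove it on regular arithmetic schemes of any dimension $n$, at all primes $p>(n+1)!$. At such primes we deduce, without resolution of singularities, that jumping numbers of ideals are rational and are computed by divisors. The main tool works at every prime: it tilts a valuation of finite log discrepancy to a variety of characteristic $p$, with control of the log discrepancies nearby.
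\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $\fra$ and $\frq$ be nonzero ideals on a regular scheme $X$. The \emph{jumping number} of $\fra$ with respect to $\frq$ is
\[
\lct^\frq(\fra)=\inf_E\frac{A(\ord_E)+\ord_E(\frq)}{\ord_E(\fra)},
\]
where $E$ runs over the prime divisors over $X$ and $A$ denotes the log discrepancy. For $\frq=\cO_X$ this is the log canonical threshold. If $\fra$ has a log resolution, the infimum is a minimum. For a graded sequence of ideals $\fra_\bullet$ one puts $\lct^\frq(\fra_\bullet)=\sup_m m\lct^\frq(\fra_m)$, and then divisors no longer suffice. One extends $A$ to real valuations, and says that a nontrivial valuation $v$ \emph{computes} $\lct^\frq(\fra_\bullet)<\infty$ if
\[
A(v)+v(\frq)=\lct^\frq(\fra_\bullet)\cdot v(\fra_\bullet),\qquad\text{where } v(\fra_\bullet)=\inf_m v(\fra_m)/m.
\]

Over $\QQ$, Jonsson and Musta\c t\u a \cite{JM} showed that computing valuations exist. They conjectured that some of them (weak version), and in fact all of them (strong version), are quasi-monomial, or equivalently Abhyankar. Dimension two is treated in \cite{FJ,JM}. Xu \cite{Xu} proved the weak version for $\frq=\cO_X$ using boundedness of complements. Recently Bao, Guan, Mi, Sun, Yuan and Zhou \cite{BGMSYZ} proved the full conjecture using strong openness and Skoda's division theorem. Canton \cite{Can} proved the existence of computing valuations in characteristic $p$, and formulated the conjecture there in terms of Abhyankar valuations.

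The proofs in \cite{Xu,BGMSYZ} depend on characteristic zero. This paper treats mixed characteristic. Throughout, $\Lambda$ is $\ZZ$ or the ring of Witt vectors of a perfect field, and $X$ is a regular, integral, separated scheme, flat and of finite type over $\Lambda$, of relative dimension $n-1$. We extend $A$ to real valuations by lower semicontinuity (see \S\ref{s:val}).

\begin{thmA}
Let $\fra_\bullet$ be a graded sequence of ideals on $X$ and $\frq$ a nonzero ideal, with $\lct^\frq(\fra_\bullet)<\infty$. Then some valuation computes $\lct^\frq(\fra_\bullet)$. If $v$ is any such valuation, and its center has residue characteristic $0$ or $p>(n+1)!$, then $v$ is Abhyankar.
\end{thmA}

The bound on $p$ depends only on the dimension. It does not involve the ideals, nor the ramification of $p$ on $X$ or along $v$. For centers of characteristic zero we merely reduce to \cite{BGMSYZ}.

The theorem has content already for a single ideal, since in mixed characteristic resolution of singularities is available only up to dimension three \cite{CP}.

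\begin{thmB}
Suppose that no prime $p\le(n+1)!$ is a residue characteristic of $X$. For all nonzero ideals $\fra\ne\cO_X$ and $\frq$, the number $\lct^\frq(\fra)$ is computed by a prime divisor over $X$. In particular, it is rational.
\end{thmB}

We do not prove either theorem at the primes $p\le(n+1)!$.

The proof has two independent parts. The first takes place on a variety of characteristic $p>(n+1)!$. We show that a non-Abhyankar valuation of finite log discrepancy can be moved so that its log discrepancy drops at a definite rate, while the values of all regular functions drop at an arbitrarily small relative rate (Theorem~\ref{t:deform}). In dimension two, this is the motion towards the root of the valuative tree used in \cite{FJ}. In general we move along a curve obtained from a generic projection of an embedding of large degree. A Chow form estimate, of the kind behind Mumford's bound for semistable singularities \cite{Mum}, shows two things: the projection is tame at the valuation, and functions have few zeros on the relevant disc of the curve. Projections of local degree less than $p$ are also used to obtain tameness in \cite{JS}. This is the only place where $p$ must be large.

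The argument does not apply on $X$ itself, because the curves it uses would not lie in the fibers of $X\to\Spec\Lambda$. The second part of the proof replaces $X$, near $v$, by an $n$-dimensional variety of characteristic $p$ (Theorem~\ref{t:tilt}). Finiteness of $A(v)$ yields rational functions $z_1,\dots,z_n$ whose $p$-power roots are almost orthogonal at $v$. The tower they generate has a field of norms, and this is the completion of a function field. We then untilt the nearby valuations of that field and compare log discrepancies. The construction builds on the fields of norms of Fontaine--Wintenberger \cite{Win} and Scholl \cite{Sch}, on Deligne's close local fields \cite{Del}, on Fontaine's computation of differentials \cite{Fon}, and on the theory of perfectoid rings \cite{Sz,KL,FF}. The valuations needed here are not discrete and may have defect.

Section~\ref{s:prelim} proves the existence of computing valuations and lists the results that we quote. Section~\ref{s:charp} contains the argument in characteristic $p$. The functions $z_i$ are constructed in \S\ref{s:kummer}, and the tilt in \S\ref{s:tilt}. Theorems A and B are proved in \S\ref{s:main}.

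\section{Preliminaries}\label{s:prelim}

\subsection{Valuations and log discrepancy}\label{s:val}
Let $K$ be the function field of $X$, and $\Val_X$ the set of real valuations of $K$ with a center on $X$, with the topology of pointwise convergence. For each nonzero ideal $\frb$, the function $v\mapsto v(\frb)$ is continuous \cite[Lemma 4.1]{JM}. A valuation $v$ with center $\zeta$ is \emph{Abhyankar} if $\ratrk(v)+\trdeg(k_v/k(\zeta))=\dim\cO_{X,\zeta}$. When $\zeta$ has characteristic $p$, we put $k=\Lambda/p$, and the condition reads $\ratrk(v)+\trdeg(k_v/k)=n$.

For a divisorial valuation $w=c\cdot\ord_E$ put $A_0(w)=c\,(1+\operatorname{length}\Omega_{\cO_w/X})$. For $v\in\Val_X$ put
\[
A(v)=\liminf_{w\to v}A_0(w),
\]
with $w$ divisorial and $w=v$ allowed. This function is homogeneous and lower semicontinuous. Lemmas~\ref{l:char0} and~\ref{l:content} show that it extends $A_0$. By continuity, $A(v)+v(\frq)\ge\lct^\frq(\fra)\,v(\fra)$ for all $v$, and the same follows for graded sequences.

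\begin{proposition}\label{p:exist}
If $\lambda=\lct^\frq(\fra_\bullet)<\infty$, then some valuation computes $\lambda$.
\end{proposition}

\begin{proof}
If $w$ is divisorial with center $\zeta$, then $w(\frb)\le\ord_\zeta(\frb)A_0(w)$. This follows by induction on the number of quadratic transforms needed to reach $w$, since the order of a strict transform does not increase. Hence $v(\frb)\le C_\frb A(v)$ on $\Val_X$ for some constant $C_\frb$. By Tychonoff's theorem, applied on a finite affine cover, the set $\{v\mid A(v)+v(\frq)\le1\}$ is compact. For $\fra_m\neq0$, its closed subset $K_m$ defined by $v(\fra_m)\ge m/\lambda$ is nonempty, and $K_{mm'}\subseteq K_m\cap K_{m'}$. A point of $\bigcap K_m$ computes $\lambda$.
\end{proof}

\begin{lemma}\label{l:char0}
If $v$ is centered on $X_\QQ$, then $A(v)$ is at least the log discrepancy of $v$ on $X_\QQ$ defined in \cite{JM}. If moreover $v$ computes $\lct^\frq(\fra_\bullet)$ on $X$, then this number is the same on $X_\QQ$, and $v$ computes it there.
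\end{lemma}

\begin{proof}
The log discrepancy of \cite{JM} is a supremum of numbers $-v(\operatorname{div}\omega)$, where $\omega=\dlog y_1\wedge\dots\wedge\dlog y_{n-1}$ is viewed as a rational section of $\omega_{X/\Lambda}$. Such a form has at most a simple pole along each divisor over $X$. Thus $A_0(w)\ge-w(\operatorname{div}\omega)$ for divisorial $w$, and the first assertion follows by continuity. The second follows from \cite[Corollary 6.9]{JM}, since jumping numbers can only increase on passing to $X_\QQ$.
\end{proof}

\subsection{Differentials of valuation rings}
Let $V$ be the ring of a real valuation $v$. The \emph{content} $\ell(N)$ of a torsion $V$-module is the supremum of the numbers $\sum v(a_i)$ over its subquotients of the form $\bigoplus_{i=1}^s V/a_i$. It is additive in exact sequences and is preserved by extension of valuation rings \cite[\S2.6]{Tem}. We use the following results of Gabber and Ramero \cite[Theorems 6.3.23 and 6.3.32]{GR}. They concern an algebraic extension $H'/H$ of real valued fields of characteristic zero, with valuation rings $V\subseteq V'$.
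\begin{itemize}
\item[(D1)] We have $H_1(\LL_{V'/V})=0$. Hence $\Omega_{V/R}\otimes V'\to\Omega_{V'/R}$ is injective for every ring $R$ mapping to $V$.
\item[(D2)] If $H'/H$ is finite, and $H$ is henselian and not discretely valued, then $v(\Tr y)\ge v(y)+\ell(\Omega_{V'/V})$ for $y\in H'$.
\end{itemize}

\subsection{Perfectoid rings}
We use the standard notation $B^\flat$, $a^\sharp$ and $\theta\colon W(B^\flat)\to B$. An element of a ring of Witt vectors is \emph{distinguished} if it equals $[a]+pu$, with $a$ topologically nilpotent and $u$ a unit.
\begin{itemize}
\item[(P1)] For a map $B\to B'$ of perfectoid rings, $\LL_{B'/B}\otimes^{\mathbf L}_\ZZ\ZZ/p=0$ \cite[Lemma 3.14]{BMS}.
\item[(P2)] Let $B$ be perfectoid, $f\in B$ and $N\ge0$. There is $f'\in B^\flat$ such that $\min\{w(f),Nw(p)\}=\min\{w(f'^\sharp),Nw(p)\}$ for all real semivaluations $w\geq0$ on $B$ with $w(p)>0$ \cite[Lemma 2.3.1]{CS}; see also \cite[Corollary 3.6.7]{KL}.
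\item[(P3)] Let $C/\QQ_p$ be complete and algebraically closed, and $F_0\subseteq C^\flat$ a perfectoid subfield. If $\theta$ is not injective on $W(\cO_{F_0})$, then the closure of $\theta(W(\cO_{F_0}))[1/p]$ is a perfectoid field whose tilt is finite over $F_0$ \cite[Chapter 3]{FF}.
\item[(P4)] Let $\mathcal B$ be the completion of $W(\cO_{C^\flat})[1/p,1/[p^\flat]]$ for the valuations $\val_r(\sum[a_i]p^i)=\min_i(\val(a_i)+ir)$, with $r\in[\frac12,2]$. It is a principal ideal domain, and its residue fields are untilts of $C^\flat$. For $0\neq f\in\mathcal B$, the number of zeros of $f$ at which $p$ has value $1$, counted with multiplicity, is the drop in slope of $r\mapsto\val_r(f)$ at $r=1$ \cite[Chapter 2]{FF}.
\end{itemize}

\section{Deforming valuations in characteristic $p$}\label{s:charp}

In this section all fields have characteristic $p$, and $q$ denotes a power of $p$.

\subsection{The Cartier operator}
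Let $K$ be a field with a $p$-basis $z=(z_1,\dots,z_n)$. Let $\Phi_q\colon K\to K^q$ be the coefficient of $(z_1\cdots z_n)^{q-1}$ in the monomial basis of $K$ over $K^q$. For a real valuation $v$ put
\[
N_q(v)=\sup_{f\ne0}\bigl(v(f)-v(\Phi_qf)\bigr),\qquad a(v,z)=\frac{N_p(v)}{p-1}\in(-\infty,\infty].
\]
This description of the log discrepancy is due to Cascini, Musta\c t\u a and Schwede for divisors, and to Canton in general \cite{Can}. We write $a(v)$ when $z$ is understood.

\begin{lemma}\label{l:cartier}
\begin{enumerate}
\item[(i)] We have $N_q(v)=(q-1)a(v)$.
\item[(ii)] For another $p$-basis $z'$, we have $a(v,z')=a(v,z)+v(\det\partial z'/\partial z)$.
\item[(iii)] If $v$ is monomial on a smooth variety over a perfect field, in \'etale coordinates $y_1,\dots,y_n$, then $a(v,y)=\sum v(y_i)$.
\item[(iv)] If $(K',v')$ extends $(K,v)$ and has the same $p$-basis, then $a(v)\le a(v')$. Equality holds if $K'/K$ is algebraic and tame at $v'$. It also holds if $v'$ is the tensor product valuation on $\Frac(K\otimes_kL)$, with $k$ algebraically closed and trivially valued, and $L$ perfect.
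\end{enumerate}
\end{lemma}

\begin{proof}
The map $\Phi_{pq}$ is $\Phi_p$ followed by the Frobenius twist of $\Phi_q$. Since $\Phi_p$ is $K^p$-linear, $N_{pq}=N_p+pN_q$, which gives (i). Assertion (ii) holds because the Cartier operator on $n$-forms is independent of coordinates. In (iii), the monomial basis of $K$ over $K^p$ is orthogonal.

The inequality in (iv) is clear. By density, $a$ is unchanged by henselization. A finite tame extension of a henselian field has an orthogonal basis $(e_j)$ such that $(e_j^p)$ is again an orthogonal basis, and $\Phi_p(\sum f_je_j^p)=\sum\Phi_p(f_j)e_j^p$. This gives the first equality. The second is proved in the same way, using orthogonal bases of finite-dimensional $k$-subspaces of $L=L^p$.
\end{proof}

\subsection{The affine line}
Let $F$ have a finite $p$-basis, and complete it by $h$ to a $p$-basis of $F(h)$. Let $y$ be a real valuation of $F(h)$. Embed $(F(h),y)$ in a complete, algebraically closed, nontrivially valued field $\Omega$, and let $h_0$ be the image of $h$. For $s\in\RR$, let $y_s$ be the valuation of $F(h)$ attached to the disc $D_s=\{\omega\in\Omega\mid\val(\omega-h_0)\ge s\}$. In terms of Hasse derivatives,
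\[
y_s(f)=\min_i\bigl(y(\partial^{[i]}f)+is\bigr)\qquad\text{for } f\in F[h].
\]
Let $\rho$ be the supremum of $\val(\alpha-h_0)$ over all $\alpha\in\Omega$ algebraic over $F$. Exact formulas related to the next estimate, in terms of key polynomials, are given in \cite{Mae}.

\begin{lemma}\label{l:line}
If $a(y)<\infty$, then $\rho<\infty$, and $a(y_s)\le a(y)-(\rho-s)/p$ for $s<\rho$.
\end{lemma}

\begin{proof}
Let $y'$ be either $y$, or $y_{s'}$ with $s'>s$. The operator $\Phi_q$ commutes with $\partial^{[qi]}$, and its image is killed by the other Hasse derivatives. So for $f\in F[h]$ we have
\[
y_s(\Phi_qf)=\min_i\bigl(y'(\Phi_q\partial^{[qi]}f)+qis\bigr).
\]
Consequently,
\begin{equation}\label{e:test}
\text{if } y'(\Phi_qf)\ge y_s(f)-N \text{ for all } f\in F[h], \text{ then } N_q(y_s)\le N.
\end{equation}
Since $y'\ge y_s$ on $F[h]$, this gives $a(y_s)\le a(y_{s'})\le a(y)$.

Suppose that $\varphi\in F[h]$ has exactly $d\ge1$ roots in $D_s$, and that they all lie in $D_{s'}$. Then $\psi=\partial^{[d]}\varphi$ has no zero in $D_s$, and $y_{s'}(\varphi)=y_s(\psi)+ds'$. Choose $q$ with $d<q\le pd$. As $\Phi_q\circ\partial^{[i]}=0$ for $0<i<q$, integration by parts gives
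\[
\Phi_q(f)=\Phi_q\bigl((f/\psi)\,\partial^{[d]}\varphi\bigr)=(-1)^d\,\Phi_q\bigl(\varphi\,\partial^{[d]}(f/\psi)\bigr).
\]
By the Cauchy estimate on $D_s$, the last argument of $\Phi_q$ has $y_{s'}$-value at least $y_s(f)+d(s'-s)$. Now \eqref{e:test} yields $N_q(y_s)\le N_q(y_{s'})-d(s'-s)$, whence
\begin{equation}\label{e:slope}
a(y_s)\le a(y_{s'})-(s'-s)/p.
\end{equation}

Given $s<s_1<\rho$, let $\varphi$ be the minimal polynomial of an algebraic point of $D_{s_1}$. The number of its roots in $D_t$ has finitely many jumps for $t\in[s,s_1]$. We use \eqref{e:slope} between the jumps and monotonicity across them, and get $a(y_s)\le a(y)-(s_1-s)/p$. Since $a(y_s)>-\infty$, the lemma follows on letting $s_1\to\rho$.
\end{proof}

\subsection{A bound on multiplicities}

\begin{lemma}\label{l:mult}
Let $Y$ be an effective $e$-cycle in $\PP^N$ over an algebraically closed field, and $Z$ an irreducible subvariety spanning $\PP^N$. Then
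\[
\mult_ZY\le\frac{(e+1)\deg Y}{N+1}.
\]
\end{lemma}

\begin{proof}
Put $\mu=\mult_ZY$, and take $N+1$ general points $P_j\in Z$ as coordinate points. The Chow form of $Y$ is an $\mathrm{SL}_{e+1}$-invariant polynomial of degree $(e+1)\deg Y$ in the coefficients $u_{ij}$ of linear forms $u_0,\dots,u_e$. If $u_1,\dots,u_e$ are general forms vanishing at $P_j$, it is the product of the values of $u_0$ on the zero-cycle that they cut out on $Y$. It is then divisible by $u_{0j}^\mu$. By invariance, every monomial of the Chow form has degree at least $\mu$ in $u_{0j},\dots,u_{ej}$. Now sum over $j$.
\end{proof}

\subsection{The deformation theorem}
For the rest of this section, $K$ is a function field of dimension $n$ over a perfect field $k$ of characteristic $p>(n+1)!$, with a fixed $p$-basis $z$. Valuations of $K$ are trivial on $k$.

\begin{theorem}\label{t:deform}
Let $v$ be a non-Abhyankar valuation of $K$ with $a(v)<\infty$, and let $S\subseteq\cO_v$ be a finitely generated $k$-algebra with fraction field $K$. For every $\eta>0$ there are valuations $v_\eps$, $0<\eps\le\eps_0$, nonnegative on $S$ and with the same center on $S$ as $v$, such that
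\begin{enumerate}
\item[(i)] for $f\in K^\times$, the function $\eps\mapsto v_\eps(f)$ is continuous, and equals $v(f)$ for small $\eps$;
\item[(ii)] $a(v_\eps)\le a(v)-\eps/p$;
\item[(iii)] $v_\eps(f)\ge(1-\eta\eps)v(f)$ for all $f\in S$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{l:cartier}(iv), we may extend $v$ to $K\bar k$ and assume that $k$ is algebraically closed. Let $r<n$ be the transcendence degree of the graded ring $\gr_vS$ over $k$. It equals $\ratrk(v)+\trdeg(k_v/k)$.

\emph{Step 1: a degeneration.} Let $\frp\subset S$ be the center of $v$. Let $t_1,\dots,t_b\in S$ lift a transcendence basis of its residue field, and put $k_1=k(t)$. Then $v$ is trivial on $k_1$, and $S_1=S\otimes_{k[t]}k_1$ has dimension $d=n-b\ge1$. Fix generators of $S$, and let $U_m\subset S_1$ be the $k_1$-span of the monomials of degree at most $m$ in them. If $D$ is the degree of the corresponding projective closure of $\Spec S_1$, then $N+1:=\dim U_m\sim Dm^d/d!$.

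Choose a $v$-orthogonal basis $1,f_1,\dots,f_N\in S$ of $U_m$. The initial forms of the $t_i$ and the $f_j$ generate the coordinate ring of a variety $Z\subseteq\AAA^b\times\AAA^N$. For large $m$ we have $\dim Z=r$. By orthogonality, no nonzero section of $\cO(l,1)$ on $\PP^b\times\PP^N$ vanishes on $Z$.

Let $Y_1$ be an effective cycle of dimension $e-b$ on $\Spec S_1$. Let $Y$ be its closure in $\PP^b\times\PP^N$ under $(t,f)$, and $Y_0$ the initial degeneration of $Y$ for the weights $v(f_j)$. Then
\[
\cO(l,1)^e\cdot Y_0=\cO(l,1)^e\cdot Y=\tbinom eb\,l^b\deg Y_1+O(l^{b-1}),
\]
where $\deg Y_1$ is computed in $\PP^N_{k_1}$. Apply Lemma~\ref{l:mult} in the embedding given by $\cO(l,1)$, and let $l\to\infty$. We obtain
\[
\mult_ZY_0\le\frac{(e+1)!}{(e-b)!}\cdot\frac{\deg Y_1}{N+1}.
\]
The cycle $\Spec S_1$ has degree $Dm^d$, and the divisor of a nonzero $f\in U_j$ has degree at most $jDm^{d-1}$. So for all large $m$,
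\begin{equation}\label{e:mult}
\mult_ZY_0\le\begin{cases}(n+1)!&\text{if } Y_1=\Spec S_1,\\ (n+1)!\,j/m&\text{if } Y_1=\operatorname{div}(f),\ 0\neq f\in U_j,\ j\ge1.\end{cases}
\end{equation}

\emph{Step 2: a tame projection.} Let $k'$ be an algebraic closure of $k(a_{ij})$, for indeterminates $a_{ij}$, and let $L=k'((T^\RR))$ be the field of Hahn series. Let $v_L$ be the tensor product valuation on $K_L=\Frac(K\otimes_kL)$. Use the coordinates $(y_j)=(t_i,\,T^{-v(f_j)}f_j)$ over $L$. In these coordinates each $Y$ specializes to $Y_0$, and $v_L$ is centered at the generic point of $Z_{k'}$. Put $h_i=\sum_ja_{ij}y_j$ for $1\le i\le n$.

Let $\Omega$ be a complete algebraically closed extension of $(K_L,v_L)$, let $x$ be the tautological $\Omega$-point, and let $\bar x$ be its reduction. The $a_{ij}$ are algebraically independent over $k(\bar x)$, and $Y_0$ is defined over $k$. Hence the equations $h_i=h_i(\bar x)$, $i\le e$, cut $Y_0$ properly at $\bar x$, with multiplicity $\mult_ZY_0$. By conservation of number \cite[\S4.4]{OP},
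\begin{equation}\label{e:count}
Y_\Omega\cap\{h_i=h_i(x),\ i\le e\}\text{ has } \mult_ZY_0 \text{ points reducing to } \bar x,
\end{equation}
counted with multiplicity.

Take $e=n$. By \eqref{e:mult} this number is less than $p$. Thus $K_L/L(h)$ is finite and separable. The conjugates of $x$ under the inertia group all reduce to $\bar x$, so there are fewer than $p$ of them. The wild inertia group therefore fixes $x$, and $K_L/L(h)$ is tame at $v_L$. The same argument applies to every valuation of $K_L$ over $L$ that is centered at the generic point of $Z_{k'}$.

\emph{Step 3: the valuations $v_\eps$.} Put $F=L(h_1,\dots,h_{n-1})$, and let $\widehat F\subset\Omega$ be its completed algebraic closure. The residue field of $v_L$ has transcendence degree $r\le n-1$ over $k'$, and the reductions of $h_1,\dots,h_r$ form a transcendence basis. So $K_L\widehat F$ is an immediate extension of $\widehat F$. Let $y$ be the restriction of $v_L$ to $F(h_n)$. We have $a(y,h)<\infty$ by Lemma~\ref{l:cartier}, so $\rho<\infty$ by Lemma~\ref{l:line}. Hence $h_n(x)$ defines a point of type 4 on the Berkovich line over $\widehat F$.

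The completed residue field of this point has no nontrivial tame extension. Consider the curve $\{h_i=h_i(x),\ i<n\}$ over $\widehat F$. Its projection to the $h_n$-line is \'etale at $x$ and induces an isomorphism of completed residue fields. It is therefore a local isomorphism \cite[Theorem 3.4.1]{Ber}. Let $\sigma$ be the local inverse, defined on a disc $D_{\rho-\eps_0}$. Let $v_{L,\eps}$ be the valuation of $K_L$ given by the image under $\sigma$ of the Gauss point of $D_{\rho-\eps}$, and put $v_\eps=v_{L,\eps}|_K$.

A nonzero rational function has finitely many zeros and poles on the disc, and none of them lies in $D_{\rho-\eps}$ for small $\eps$. This proves (i), and its analogue for $K_L$. After shrinking $\eps_0$, we may assume the following: the image of $\sigma$ reduces to $\bar x$ and lies in the \'etale locus of $h$; the function $\det\partial h/\partial z$ has constant valuation on it; and $v_\eps(\frp)=v(\frp)$. In particular $v_\eps$ is trivial on $k_1$ and has center $\frp$.

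\emph{Step 4: estimates.} By Step 2, $K_L/L(h)$ is tame at $v_{L,\eps}$ as well. Lemmas~\ref{l:cartier} and~\ref{l:line} give
\[
a(v_\eps,z)-a(v,z)\le a(v_{L,\eps},h)-a(v_L,h)=a(y_{\rho-\eps},h)-a(y,h)\le-\eps/p,
\]
which is (ii).

By \eqref{e:mult} and \eqref{e:count} with $e=n-1$, a nonzero $f\in U_j$ has at most $(n+1)!\,j/m$ zeros on the image of $\sigma$. Therefore
\begin{equation}\label{e:loss}
v_\eps(f)\ge v(f)-\eps\,(n+1)!\,j/m\qquad\text{for } f\in U_j.
\end{equation}
The ideal $\frp S_1$ is maximal, so there is an integer $C$, independent of $m$, with $S_1=U_{Cj}+\frp^jS_1$ for all $j\geq1$. Let $0\neq f\in\frp$, and put $j=\lceil v(f)/v(\frp)\rceil\le2v(f)/v(\frp)$. Write $f=f'+f''$ with $f'\in U_{Cj}$ and $f''\in\frp^jS_1$. Then $v_\eps(f'')\ge v(f)$ and $v(f')\ge v(f)$. Applying \eqref{e:loss} to $f'$ gives (iii), provided $m\ge2C(n+1)!/(\eta\,v(\frp))$. For $f\notin\frp$, assertion (iii) is clear.
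\end{proof}

By \cite{KK}, a nontrivial Abhyankar valuation of $K$ is a monomial valuation $\val_\alpha$ at a smooth point of some model, with rationally independent weights $\alpha$. It follows, using Lemma~\ref{l:cartier}, that for each $f\in K^\times$
\begin{equation}\label{e:linear}
\val_\beta(f)\text{ and } a(\val_\beta)\text{ are integral linear functions of } \beta\text{ near }\alpha.
\end{equation}
For rational $\beta$, the valuation $\val_\beta$ is divisorial.

\begin{corollary}\label{c:approx}
Let $v$ be a nontrivial valuation with $a(v)<\infty$, let $\Sigma\subset K^\times$ be finite, and let $\tau>0$. There is a divisorial valuation $u$ with $a(u)\le a(v)+\tau$ and $|u(f)-v(f)|\le\tau|v(f)|$ for $f\in\Sigma$.
\end{corollary}

\begin{proof}
If $v$ is Abhyankar, use \eqref{e:linear}. Otherwise apply Theorem~\ref{t:deform}, with $S$ chosen so that $k_v$ is algebraic over the residue field of the center. For small $\eps$, the valuation $v_\eps$ agrees with $v$ on $\Sigma$, and on finitely many functions whose values span $\QQ\, v(K^\times)$. Its residual transcendence degree is at least that of $v$. As $v_\eps\ne v$, continuity gives arbitrarily small $\eps$ for which $v_\eps$ takes a value outside the countable set $\QQ\, v(K^\times)$. Replacing $v$ by such a $v_\eps$ raises the rational rank and lowers $a$. After at most $n$ steps we reach an Abhyankar valuation.
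\end{proof}

\section{Kummer coordinates}\label{s:kummer}

We return to the scheme $X$ and its function field $K$. In this section and the next, the prime $p$ is arbitrary. Let $v\in\Val_X$ satisfy $v(p)>0$, and let $V=\cO_v$. Extend $v$ to $\bar K$, with valuation ring $\cO$ and completion $C$.

\subsection{Differentials of $\cO$}

\begin{lemma}\label{l:M}
Let $R$ be a regular domain of finite type over $\Lambda$ with fraction field $K$, and let $\zeta\in\Spec R$ have characteristic $p$. After shrinking $\Spec R$ around $\zeta$, there are nonzero $x_1,\dots,x_n\in R$ with the following property. For every $v$ as above with $R\subseteq\cO$, we have $H_1(\LL_{\cO/R})=0$, and
\[
\Omega_{\cO/R}=\bigoplus_{i=1}^n\ \bigcup_{q=p^j}\cO\cdot d(x_i^{1/q})\simeq(\bar K/\cO)^n.
\]
The annihilator of $d(x_i^{1/q})$ is generated by $qx_i^{1-1/q}$.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_c$ be regular parameters at $\zeta$, and let the remaining $x_i$ lift a separating transcendence basis of $k(\zeta)/k$. Then $\Lambda[x]\to R$ is unramified at $\zeta$. So near $\zeta$ we have $R=Q/(\varphi)$, with $Q$ \'etale over the polynomial ring $\Lambda[x]$ and $\varphi=p-\sum_{i\le c}b_ix_i$. The $p$-adic completion of $Q[x^{1/p^\infty}]$ is $W((Q/p)_\perf)$. In this ring, $\varphi$ is a Teichm\"uller element plus $p$ times a unit, after further shrinking. Hence the $p$-adic completion of $R_\infty=R\otimes_{\Lambda[x]}\Lambda[x^{1/p^\infty}]$ is perfectoid.

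A choice of roots gives a map $R_\infty\to\cO$. The complex $\LL_{\cO/R_\infty}$ vanishes modulo $p$ by (P1). It vanishes after inverting $p$ because $\bar K/K$ is separable. So it is zero, and $\LL_{\cO/R}=\LL_{R_\infty/R}\otimes^{\mathbf L}\cO$. The latter is computed from the equations $X_i^q=x_i$.
\end{proof}

Put $M=\Omega_{\cO/X}$. By (D1), $\Omega_{V/X}\otimes\cO$ is a submodule of $M$. Let $\widetilde M$ be the inverse limit of $M$ under multiplication by $p$. It is an $n$-dimensional $C$-vector space, and $M=\widetilde M/E$ for a lattice $E$. For $0\ne b\in\cO$, with a compatible system of roots $b^\flat$, put
\[
D(b^\flat)=\bigl(b^{1-1/p^j}d(b^{1/p^j})\bigr)_{j\ge0}\in\widetilde M.
\]
This element lifts $db$. The map $D$ satisfies the Leibniz rule, so that
\begin{equation}\label{e:root}
D(b^\flat)=q\,b^{1-1/q}D\bigl((b^\flat)^{1/q}\bigr).
\end{equation}
By Lemma~\ref{l:M}, the $D(x_i^\flat)$ form a basis of $E$. Let $E_v\subseteq\widetilde M$ be the inverse image of $\Omega_{V/X}\otimes\cO$. It is generated by the $D(b^\flat)$ with $b\in V$, and $\Omega_{\cO/V}=\widetilde M/E_v$.

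\subsection{Comparison with the log discrepancy}

\begin{lemma}\label{l:content}
We have $\ell(E_v/E)\le A(v)$. If $v$ is discrete and $A(v)<\infty$, then $v$ is divisorial and $A(v)=A_0(v)$.
\end{lemma}

\begin{proof}
For $0\ne b\in V$, let $\dlog b\in M$ be the image of $D(b^\flat)/b$. It equals $qb^{-1/q}d(b^{1/q})$ for large $q$. Let $c(v)\ge\ell(E_v/E)$ be the content of the module generated by these elements. It does not depend on the extension of $v$ to $\bar K$. Suppose that $v$ is divisorial, with uniformizer $\pi$. By (D1), the annihilator of $d(\pi^{1/p})$ in $\Omega_{\cO/V}$ is generated by $p\pi^{1-1/p}$. So $D(\pi^\flat)$ is primitive in $E_v$, and $c(v)=\ell(E_v/E)+v(\pi)=A_0(v)$.

We show that $c(v)\le A(v)$ for every $v$. Take divisorial valuations $w_i\to v$ with $A_0(w_i)\to A(v)$, extend them to $\bar K$, and pass to an ultrafilter. Use their limit as the extension of $v$. The elements $b\in\bar K$ with $w_i(b)\ge0$ for almost all $i$ form a valuation ring $\cO^*$, of which $\cO$ is a localization. Choose $R$ and $x$ as in Lemma~\ref{l:M}, around the center of $\cO^*$ on $X$. Almost all $w_i$ are centered on $\Spec R$.

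Given finitely many nonzero $b_j\in\cO^*\cap K$, there are identities
\[
e\cdot qb_j^{-1/q}d(b_j^{1/q})=\sum_lc_{jl}\,d(x_l^{1/q'})\quad\text{in }\Omega_{\cO^*/R},
\]
with $e,c_{jl}\in\cO^*$ and $v(e)=0$. They involve finitely many elements of $\cO^*$, so they hold for almost all $w_i$ as well. Let $\mathfrak d$ be the ideal of maximal minors of the matrix formed by $(c_{jl})$ and $\operatorname{diag}(q'x_l^{1-1/q'})$. By Lemma~\ref{l:M}, for $w=v$ or $w=w_i$ the right-hand sides generate a module of content $\sum_lw(q'x_l^{1-1/q'})-w(\mathfrak d)$. For $w=w_i$ this is at most $c(w_i)=A_0(w_i)$. Passing to the limit, and then to the supremum over the $b_j$, gives $c(v)\le A(v)$.

It remains to show that $\ell(E_v/E)=\infty$ if $v$ is discrete but not divisorial. In that case, the successive local quadratic transforms $R_j$ of $X$ along $v$ all have dimension at least two. So each $\Omega_{R_{j+1}/R_j}\otimes\cO$ has content at least $v(\pi)$. By Lemma~\ref{l:M}, it is the kernel of $\Omega_{\cO/R_j}\to\Omega_{\cO/R_{j+1}}$. Hence the kernel of $M\to\Omega_{\cO/V}$ has infinite content.
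\end{proof}

\subsection{Almost orthogonal roots}
From now until the end of \S\ref{s:tilt}, we assume that $v$ is not discrete, that $v(p)=1$, and that $A(v)<\infty$. We fix an affine neighborhood $\Spec R$ of the center of $v$. Let $H\subset C$ be the completion of $K$, and put $\delta=1/(10p)$.

\begin{proposition}\label{p:kummer}
There are $z_1,\dots,z_n,g\in V$, compatible systems of roots $z_i^\flat$, and a number $\gamma\in[0,\delta)$, with the following properties.
\begin{enumerate}
\item[(i)] We have $K=\Frac\Lambda[z]$ and $\gamma+v(g)\le A(v)$.
\item[(ii)] For $q=p^j$, the field $H_j=H(z_1^{1/q},\dots,z_n^{1/q})$ has degree $q^n$ over $H$. If $y=\sum b_\alpha z^\alpha$, with $b_\alpha\in H$ and $\alpha\in[0,1)^n\cap q^{-1}\ZZ^n$, then $v(b_\alpha)\ge v(y)-\gamma$ for all $\alpha$.
\item[(iii)] There is a finitely generated $R$-algebra $R'\subseteq V$, containing $z$ and $g$, such that every divisorial valuation $w$ centered on $R'$, with uniformizer $\pi_w$, satisfies
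\[
A_0(w)\le w(g)+\ell(\Omega_{\cO_w/\Lambda[z]})+w(\pi_w).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{l:content}, finitely many of the $D(b^\flat)$, $b\in V$, generate a lattice $E'\supseteq E$ with $\gamma:=\ell(E_v/E')<\delta$. Among them choose a basis $D(z_1^\flat),\dots,D(z_n^\flat)$ of $E'$. An element $e\in1+p^3V$ is a $p$-th power in the henselization of $V$, so $D(e^\flat)\in pE_v\subseteq\frm_CE'$ for suitable roots. We may therefore multiply the $z_i$ by such elements. In this way we make $z_1,\dots,z_{n-1}$ a transcendence basis of $K$ over $\Frac\Lambda$, and $z_n$ a primitive element.

The submodule of $\Omega_{V/X}$ generated by the $dz_i$ becomes $E'/E$ over $\cO$, so it is finitely presented. Let $g$ be the determinant of an $n\times n$ presentation matrix. Then $\gamma+v(g)=\ell(E_v/E)\le A(v)$, which proves (i). The $n$ relations already hold in $\Omega_{R'/R}$ for a large finitely generated $R'\subseteq V$. For $w$ as in (iii), the $dz_i$ then generate a submodule of $\Omega_{\cO_w/X}$ of content at most $w(g)$. The quotient by this submodule is a quotient of $\Omega_{\cO_w/\Lambda[z]}$. This proves (iii).

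Put $\Delta=nj+(1-1/q)\sum v(z_i)$. By \eqref{e:root}, the $d(z_i^{1/q})$ generate a submodule of $\widetilde M/E_v$ of content at least $\Delta-\gamma$. Apply (D2) over the henselization of $K$, and complete. We get
\[
v(\Tr_{H_j/H}y)\ge v(y)+\Delta-\gamma\qquad\text{for } y\in H_j.
\]
Taking $y=1$ shows that $q^n$ divides $[H_j:H]$, so the degree is $q^n$. Finally $b_\alpha=q^{-n}\Tr(yz^{-\alpha})$, which gives the inequality in (ii).
\end{proof}

\section{Tilting a valuation}\label{s:tilt}

We keep the notation of Proposition~\ref{p:kummer}.

\begin{theorem}\label{t:tilt}
There are a finitely generated $k$-domain $S$ of dimension $n$, a $p$-basis $z^\flat$ of $K^\flat=\Frac S$, and a nonzero $\varpi\in S$, with the following properties. Let $\cU$ be the set of real valuations $u$ of $K^\flat$ with $u\ge0$ on $S$ and $u(\varpi)>0$, and write $a(u)=a(u,z^\flat)$. Then each $u\in\cU$ determines a semivaluation $u^\sharp\ge0$ on $R'$, and:
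\begin{enumerate}
\item[(i)] There is $v^\flat\in\cU$ with $(v^\flat)^\sharp=v$. It is Abhyankar if and only if $v$ is.
\item[(ii)] We have $a(v^\flat)<\delta$ and $a(v^\flat)+v(g)\le A(v)$.
\item[(iii)] For $f\in R'$ and $N\ge0$ there is $f^\flat\in S_\perf$ such that, for all $u\in\cU$,
\[
\min\{u^\sharp(f),Nu(\varpi)\}=\min\{u(f^\flat),Nu(\varpi)\}.
\]
\item[(iv)] If $u\in\cU$ is divisorial, sufficiently close to $v^\flat$, and $a(u)<\delta$, then $u^\sharp$ is a divisorial valuation of $K$, and $A_0(u^\sharp)\le a(u)+u^\sharp(g)$.
\end{enumerate}
\end{theorem}

The proof occupies this section.

\subsection{The field of norms}
Write $\val$ for the valuations of $C$ and $C^\flat$, and $I$ for the ideal $\{\val\ge1/2\}$ in either valuation ring. The map $\sharp$ identifies $\cO_{C^\flat}/I$ with $\cO_C/I$. Let $H_\infty$ be the completion of $\bigcup H_j$. Let $P\in\Lambda[Z_1,\dots,Z_n]$ be the irreducible polynomial with $P(z)=0$.

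\begin{proposition}\label{p:norms}
The $z_i^\flat$ are algebraically independent over $k$. The field $H_\infty$ is perfectoid, and $H_\infty^\flat$ is the completed perfection of a finite separable extension $K^\flat$ of $k(z^\flat)$. If $v^\flat=\val|_{K^\flat}$, then
\begin{enumerate}
\item[(i)] $b^\sharp\in\cO_H+I$ for every $b\in\cO_{v^\flat}$;
\item[(ii)] the inequality of Proposition~\ref{p:kummer}(ii) holds for sums $\sum b_\alpha(z^\flat)^\alpha$ with $b_\alpha\in K^\flat$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first note that
\begin{equation}\label{e:frob}
y\in\cO_{H_{j+1}}+\{\val\ge1/4\}\quad\text{implies}\quad y^p\in\cO_{H_j}+I.
\end{equation}
Indeed, an element $\sum b_\alpha z^\alpha$ of $\cO_{H_{j+1}}$ has $v(b_\alpha)\ge-\gamma$. So its $p$-th power differs from $\sum b_\alpha^pz^{p\alpha}\in H_j$ by an element of value at least $1-p\gamma$. Consider
\[
V'=\{b\in\cO_{C^\flat}\mid(b^{1/p^j})^\sharp\in\cO_{H_j}+I\text{ for all } j\ge0\}.
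\]
This is a closed subring containing $k$ and the $z_i^\flat$. Let $b,b'\in V'$, with $b'\neq0$ and $\val(b)\ge\val(b')$. For large $j$ we have $((b/b')^{1/p^j})^\sharp\in\cO_{H_j}+\{\val\ge1/4\}$, so $b/b'\in V'$ by \eqref{e:frob}. Thus $V'$ is the valuation ring of a complete subfield $H'\subseteq C^\flat$.

The inequality in (ii) holds for coefficients in $H'$. To see this, scale so that $\min\val(b_\alpha)=0$, reduce modulo $I$, and apply Proposition~\ref{p:kummer}(ii). In particular the $z_i^\flat$ are $p$-independent in $H'$, hence algebraically independent over $k$.

The element $P(z^\flat)$ is nonzero and has positive value. So the completed perfection $F_0$ of $k(z^\flat)$ is a perfectoid field, and $P([z^\flat])$ is a nonzero element of $W(\cO_{F_0})$ killed by $\theta$. The perfectoid field provided by (P3) contains $\Lambda$ and all roots $z_i^{1/q}$. It is contained in $H_\infty$, because $\sharp$ maps the perfection of $V'$ into $H_\infty$. Hence it equals $H_\infty$, and $H^\flat_\infty/F_0$ is finite. By Krasner's lemma, $H_\infty^\flat=F_0K^\flat$ for a finite separable extension $K^\flat/k(z^\flat)$.

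It remains to show that $K^\flat\subseteq H'$. A complete field is separably closed in its completed perfection, so it suffices to show that $H'_\perf$ is dense in $H_\infty^\flat$. This follows once the Frobenius maps $\cO_{H_{j+1}}/I\to\cO_{H_j}/I$ are known to be surjective. Let $y\in\cO_{H_j}$. As $H_\infty$ is perfectoid, $y\equiv(\sum b_\alpha z^\alpha)^p$ modulo $p$, for a finite sum lying in $\cO_{H_\infty}$. The projection onto $H_j$ that discards the other monomials lowers values by at most $\gamma$. Apply it to $y-\sum b_\alpha^pz^{p\alpha}$. We find that $y$ differs from the $p$-th power of $\sum_{\alpha\in p^{-j-1}\ZZ^n}b_\alpha z^\alpha$ by an element of value at least $1-(p+1)\gamma\ge1/2$.
\end{proof}

By (ii), $N_q(v^\flat)\le q\gamma$ for all $q$, so $a(v^\flat)\le\gamma$. This gives Theorem~\ref{t:tilt}(ii). The fields $H_\infty$ and $H_\infty^\flat$ have the same value group and the same residue field, so $v$ is Abhyankar if and only if $v^\flat$ is.

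\begin{lemma}\label{l:rigid}
Let $\iota,\iota'$ be isometric embeddings of $(K^\flat,v^\flat)$ in a valued field. If they agree on $z^\flat$, and are congruent modulo $I$ on $\cO_{v^\flat}$, then they are equal.
\end{lemma}

\begin{proof}
Let $d\ge1/2$ be the infimum of $\val(\iota b-\iota'b)$ over $b\in\cO_{v^\flat}$. Each such $b$ equals $\sum b_\beta^p(z^\flat)^\beta$, with $0\le\beta_i<p$ and $v^\flat(b_\beta)\ge-\gamma$. Since $b_\beta$ or its inverse is integral, $\val(\iota b_\beta-\iota'b_\beta)\ge d-2\gamma$. Hence $d\ge p(d-2\gamma)$, which forces $d=\infty$.
\end{proof}

\subsection{A family of untilts}
Let $\xi$ generate the kernel of $\theta$ on $W(\cO_{H_\infty^\flat})$, and write $P([z^\flat])=\xi\chi$. We claim that $\theta(\chi)\ne0$. Choose $i$ with $\partial_iP(z)\ne0$, and let $\epsilon=(1,\zeta_p,\zeta_{p^2},\dots)$. By Proposition~\ref{p:kummer}(ii), some continuous automorphism of $C/H$ multiplies $z_i^\flat$ by $\epsilon$ and fixes the other $z_l^\flat$. Modulo $\xi^2$, it changes $P([z^\flat])$ by $([\epsilon]-1)[z_i^\flat]\,\partial_iP([z^\flat])$, which is nonzero. So $P([z^\flat])\notin(\xi^2)$, as claimed.

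Fix $0\neq\varpi\in K^\flat$ with $v^\flat(\varpi)>0$, and let $J=(p,[\varpi])$. By the claim, $J^e\subseteq(\xi,\chi)$ for some $e$. Consider finitely generated $k$-algebras $S\subseteq\cO_{v^\flat}$, with fraction field $K^\flat$, containing $z^\flat$ and $\varpi$. Let $W_S$ be the ring of Witt vectors of the $\varpi$-adic completion of $S_\perf$. It is $J$-adically complete, and
\[
\varinjlim_SW_S/J^N=W(\cO_{H_\infty^\flat})/J^N\qquad\text{for all } N.
\]
For large $S$ we can therefore approximate $\xi$ and $\chi$ modulo $J^{2e+2}$ by $\xi_0,\chi_0\in W_S$, in such a way that $\xi_0$ is distinguished, $P([z^\flat])-\xi_0\chi_0\in J^{2e+2}$, and $J^e\subseteq(\xi_0,\chi_0)$ in $W_S$. For the last inclusion we use Nakayama's lemma.

If the error in the factorization lies in $J^N$, we can correct the factors by elements of $J^{N-e}$, so that the new error lies in $J^{2N-2e}$. Iterating, we obtain
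\begin{equation}\label{e:factor}
P([z^\flat])=\xi_S\chi_S\quad\text{in } W_S,
\end{equation}
with $\xi_S\equiv\xi_0$ and $\chi_S\equiv\chi_0$ modulo $J^{e+2}$. Then $\xi_S$ is distinguished. In $H_\infty$ we have $\theta(\chi_S)\ne0$, and hence $\theta(\xi_S)=0$. When $S$ is enlarged, we keep the images of $\xi_S$ and $\chi_S$.

The ring $W_S/\xi_S$ is perfectoid, and it is an algebra over $\Lambda[z]=\Lambda[Z]/(P)$ via $Z\mapsto[z^\flat]$. For $u\in\cU$, let $C_u^\flat$ be a completed algebraic closure of $(K^\flat,u)$, and $C_u$ its untilt defined by $\xi_S$. Let $u^\sharp$ be the resulting semivaluation on $\Lambda[z]$. Then $(v^\flat)^\sharp=v$. By (P2), the assertion of Theorem~\ref{t:tilt}(iii) holds for $f\in\Lambda[z]$.

To pass to $R'$, write generators of $R'$ as $g_l/h$, with $g_l\in\Lambda[z]$ and $0\ne h\in p\Lambda[z]$. Choose $N$ with $(N-1)v^\flat(\varpi)\ge v(h)$, and take $g_l^\flat$ and $h^\flat$ for this $N$. Enlarge $S$ so that it is normal, and so that $S_\perf$ contains $\varpi^{N-1}/h^\flat$ and all $g_l^\flat/h^\flat$. For $u\in\cU$ we then have $u^\sharp(g_l)\ge u^\sharp(h)=u(h^\flat)$. So $C_u$ has characteristic zero, and $u^\sharp$ extends to a nonnegative semivaluation on $R'$.

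Given $f=f_1/h^d\in R'$ with $f_1\in\Lambda[z]$, put $f^\flat=f_1^\flat/(h^\flat)^d$, where $f_1^\flat$ is taken to sufficiently high precision. This element satisfies the required equality, so $u(f^\flat)\ge0$ for $u\in\cU$. It also lies in $S_\perf[1/\varpi]$. As $S$ is normal, $f^\flat\in S_\perf$. This proves (i) and (iii) of Theorem~\ref{t:tilt}. In particular, $u^\sharp(f)$ is continuous in $u$ for every $f\in R'$.

\subsection{Divisorial valuations}
We need to know that, near $v^\flat$, a change in the roots of $z$ does not lead to a zero of the factor $\chi_S$.

\begin{lemma}\label{l:sheet}
The following holds for all $u\in\cU$ sufficiently close to $v^\flat$. Let $\Omega/\QQ_p$ be complete and algebraically closed, with $\val(p)=1$. Let $\iota,\iota'\colon(K^\flat,u)\to\Omega^\flat$ be isometric embeddings such that
\[
\val(\iota b-\iota'b)\ge3/4\ \text{ for } b\in\cO_u,\qquad(\iota z_i^\flat)^\sharp=(\iota'z_i^\flat)^\sharp\ \text{ for all } i,\qquad\theta(\iota\xi_S)=0.
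\]
Then $\theta(\iota'\chi_S)\ne0$.
\end{lemma}

\begin{proof}
Suppose that there are counterexamples with $u\to v^\flat$. Pass to an ultrafilter, and to the completed real valued ultraproduct of the fields $\Omega$. The maps $\sharp$ and $\theta$ are compatible with this passage, and $u(\varpi)$ is bounded below. So we obtain a counterexample with $u=v^\flat$.

In that case $\iota$ is the tilt of an embedding $H_\infty\to\Omega$, which we treat as an inclusion. The elements $\iota'z_i^\flat$ are other compatible systems of roots of the $z_i$. Since $[H_j:H]=p^{nj}$, there is an isometric $H$-embedding $\sigma\colon H_\infty\to\Omega$ with $\sigma^\flat(z^\flat)=\iota'(z^\flat)$. By Proposition~\ref{p:norms}(i), $\sigma^\flat\equiv\iota$ modulo $I$ on $\cO_{v^\flat}$. Lemma~\ref{l:rigid} now gives $\iota'=\sigma^\flat$. Therefore $\theta(\iota'\chi_S)=\sigma(\theta(\chi_S))\ne0$, a contradiction.
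\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:tilt}(iv)]
After rescaling $u$ by a factor close to $1$, we may assume that $u^\sharp(p)=1$, that $a(u)<2\delta$, and that Lemma~\ref{l:sheet} applies.

\emph{Step 1: a lift of $\cO_u$.} The ring $\cO_u$ is a localization of a smooth $k$-algebra containing $z^\flat$. After shrinking, lift this algebra to a smooth $\Lambda$-algebra $Q$. Let $t,Z_1,\dots,Z_n\in Q$ lift a uniformizer of $\cO_u$ and the $z_i^\flat$. Let $\Delta\in Q$ be the Jacobian of $Z$ with respect to a generator of $\Omega^n_{Q/\Lambda}$. Bars denote reduction modulo $p$. By Lemma~\ref{l:cartier},
\begin{equation}\label{e:au}
a(u)=u(\bar t)+u(\bar\Delta).
\end{equation}
Let $\frS$ be the completion of $Q$ at the prime ideal defined by $u$. It is a two-dimensional regular local ring with parameters $p$ and $t$.

By smoothness, the inclusion $Q/p\to\cO_{C_u^\flat}$ lifts to $\mu_0\colon Q\to W(\cO_{C_u^\flat})$, and $\mu_0(Z)\equiv[z^\flat]$ modulo $p$. Choose $\varpi'\in C_u^\flat$ of value $1/2$, and let $\mathcal R$ be the $[\varpi']$-adic completion of $W(\cO_{C_u^\flat})[p/[\varpi']]$. In $\mathcal R$, the element $\mu_0(\Delta)$ is $[\bar\Delta]$ times a unit, and $2u(\bar\Delta)<1/2$. Newton's method gives a map $\mu\colon Q\to\mathcal R$ with
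\begin{equation}\label{e:mu}
\mu(Z)=[z^\flat]\qquad\text{and}\qquad\mu\equiv\mu_0\pmod{p/[\bar\Delta]}.
\end{equation}
It extends to $\frS$. We compose it with the natural map from $\mathcal R$ to the ring $\mathcal B$ of (P4).

The homomorphism $\theta\mu\colon\frS\to\cO_{C_u}$ kills $P(Z)$, hence it kills an irreducible factor $G$ of $P(Z)$ in $\frS$. Let $d$ be the order of $G$ modulo $t$.

\emph{Step 2: we have $d=1$.} Since $\frS$ is complete and $G$ is irreducible, the Newton polygon of $G$ in $(p,t)$ has a single edge. As $\theta\mu(G)=0$, this edge corresponds to the weights $(1,u(\bar t))$. By \eqref{e:mu}, $\val_r\circ\mu$ takes the values $r$ and $u(\bar t)$ on $p$ and $t$, and vanishes on units. So it is the monomial valuation with these weights: this is clear for generic $r$, and follows for all $r$ by continuity. By (P4), $\mu(G)$ has $d$ zeros at which $p$ has value $1$.

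Let $\theta'\colon\mathcal B\to C'$ be one of these zeros. Both $C_u$ and $C'$ are valued extensions of the complete discretely valued field $\Frac(\frS/G)$. Embed them in a common complete algebraically closed extension $\Omega$ of that field. Tilting gives two isometric embeddings $\iota,\iota'$ of $(K^\flat,u)$ in $\Omega^\flat$. If $b\in\cO_u$, then by \eqref{e:mu} both $(\iota b)^\sharp$ and $(\iota'b)^\sharp$ agree with the image of a lift of $b$ to $\frS$, up to an error of value at least $1-2\delta$. For $b=z_i^\flat$, both equal the image of $Z_i$. Lemma~\ref{l:sheet} shows that $\theta'(\chi_S)\ne0$.

By \eqref{e:factor}, $\mu(G)$ divides $\xi_S\chi_S$. The element $\xi_S$ has only one zero, which is simple. Hence $d=1$.

\emph{Step 3: conclusion.} The ring $\frS/G$ is now a discrete valuation ring, with uniformizer $t$ and residue field $k_u$. Let $K_1$ be the fraction field of the image of $Q$ in it, and $w_1$ the induced valuation. We have $w_1(t)=u(\bar t)$ and $w_1(\Delta)=u(\bar\Delta)$. In particular $\Delta\ne0$ in $K_1$, so $K_1$ is finite over the fraction field of the image of $\Lambda[z]$. Since $\trdeg(k_u/k)=n-1$, the field $K_1$ has transcendence degree at least $n-1$ over $\Frac\Lambda$. It follows that $\Lambda[z]\to K_1$ is injective, that $K_1/K$ is finite, and that $w=w_1|_K=u^\sharp$ is divisorial.

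The local ring of $Q$ is dense in $\cO_{w_1}$, so $\ell(\Omega_{\cO_{w_1}/\Lambda[z]})\le w_1(\Delta)$. The usual lower bound for the different gives $\ell(\Omega_{\cO_{w_1}/\cO_w})\ge w(\pi_w)-w_1(t)$. By (D1) and \eqref{e:au},
\[
\ell(\Omega_{\cO_w/\Lambda[z]})+w(\pi_w)\le w_1(\Delta)+w_1(t)=a(u).
\]
We conclude by Proposition~\ref{p:kummer}(iii).
\end{proof}

\section{Valuations computing jumping numbers}\label{s:main}

\subsection{Proof of Theorem A}
Existence is Proposition~\ref{p:exist}. Let $v$ compute $\lambda=\lct^\frq(\fra_\bullet)$. If its center has characteristic zero, then $v$ is Abhyankar by Lemma~\ref{l:char0} and \cite[Theorem 1.7]{BGMSYZ}.

Suppose that the center has characteristic $p>(n+1)!$, and that $v$ is not Abhyankar. Normalize $v$ by $v(p)=1$. Since $A(v)<\infty$, Lemma~\ref{l:content} shows that $v$ is not discrete. So Theorem~\ref{t:tilt} applies, and $v^\flat$ is not Abhyankar. Choose a section $s\in R$ of $\frq$ with $v(s)=v(\frq)$. Then
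\begin{equation}\label{e:start}
a(v^\flat)+v(gs)\le A(v)+v(\frq)=\lambda\,v(\fra_\bullet).
\end{equation}
On the other hand, for every nonzero ideal $\fra\neq\cO_X$ and every $u$ as in Theorem~\ref{t:tilt}(iv),
\begin{equation}\label{e:compete}
\lct^\frq(\fra)\,u^\sharp(\fra)\le A_0(u^\sharp)+u^\sharp(\frq)\le a(u)+u^\sharp(gs).
\end{equation}

Apply Theorem~\ref{t:deform} to $S$ and $v^\flat$, with $\eta=1/(2p\lambda\,v(\fra_\bullet))$, and call the resulting valuations $u_\eps$. Fix $\eps<1/\eta$ so small that $u_\eps$ lies in the interior of the neighborhood in Theorem~\ref{t:tilt}(iv), and that $u_\eps^\sharp(gs)=v(gs)$. This is possible by Theorem~\ref{t:deform}(i) and Theorem~\ref{t:tilt}(iii). The inequality of Theorem~\ref{t:deform}(iii) extends to $S_\perf$, so Theorem~\ref{t:tilt}(iii) also gives
\[
u_\eps^\sharp(f)\ge(1-\eta\eps)v(f)\qquad\text{for all } f\in R.
\]

Let $m$ be such that $\fra_m\ne0$. Approximate $u_\eps$ by divisorial valuations $u\in\cU$, using Corollary~\ref{c:approx}, and pass to the limit in \eqref{e:compete} with $\fra=\fra_m$. Together with \eqref{e:start}, this gives
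\[
m\lct^\frq(\fra_m)\,(1-\eta\eps)\,v(\fra_\bullet)\le a(u_\eps)+v(gs)\le\lambda\,v(\fra_\bullet)-\eps/p.
\]
The number $\eps$ does not depend on $m$. Taking the supremum over $m$, we obtain $\eta\lambda\,v(\fra_\bullet)\ge1/p$, which contradicts the choice of $\eta$.\qed

\subsection{Proof of Theorem B}
Apply Theorem A to the sequence $\fra_m=\fra^m$. We get an Abhyankar valuation $v$ computing $\lambda=\lct^\frq(\fra)$. If its center has characteristic zero, then by Lemma~\ref{l:char0} a divisor on a log resolution of $\fra$ over $X_\QQ$ computes $\lambda$. If the center has characteristic $p$ and $v$ is discrete, we conclude by Lemma~\ref{l:content}.

In the remaining case, normalize $v$ and apply Theorem~\ref{t:tilt}. The valuation $v^\flat$ is Abhyankar, say $v^\flat=\val_\alpha$ as in \eqref{e:linear}. For $\beta$ near $\alpha$ we have $\val_\beta\in\cU$. With $s$ as above, the function
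\[
\beta\longmapsto a(\val_\beta)+\val_\beta^\sharp(gs)-\lambda\,\val_\beta^\sharp(\fra)
\]
is linear near $\alpha$, by \eqref{e:linear}, Theorem~\ref{t:tilt}(iii) and the rational independence of the weights $\alpha$. It is nonnegative at rational $\beta$ by \eqref{e:compete}, and nonpositive at $\alpha$ by \eqref{e:start}. So it vanishes identically near $\alpha$. For rational $\beta$ close to $\alpha$, equality then holds throughout \eqref{e:compete}, and the divisorial valuation $\val_\beta^\sharp$ computes $\lambda$.\qed

\begin{thebibliography}{BGMSYZ}

\bibitem[BGMSYZ]{BGMSYZ} S.~Bao, Q.~Guan, Z.~Mi, X.~Sun, Z.~Yuan and X.~Zhou, \emph{Zhou valuations, asymptotic jumping numbers and quasi-monomiality}, arXiv:2612.49227.

\bibitem[Ber]{Ber} V.~Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES \textbf{78} (1993).

\bibitem[BMS]{BMS} B.~Bhatt, M.~Morrow and P.~Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES \textbf{128} (2018).

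\bibitem[Can]{Can} E.~Canton, \emph{Berkovich log discrepancies in positive characteristic}, arXiv:1711.03002.

\bibitem[\v CS]{CS} K.~\v Cesnavi\v cius and P.~Scholze, \emph{Purity for flat cohomology}, Ann. of Math. \textbf{199} (2024).

\bibitem[CP]{CP} V.~Cossart and O.~Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra \textbf{529} (2019).

\bibitem[Del]{Del} P.~Deligne, \emph{Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.

\bibitem[FF]{FF} L.~Fargues and J.-M.~Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque \textbf{406} (2018).

\bibitem[FJ]{FJ} C.~Favre and M.~Jonsson, \emph{Valuations and multiplier ideals}, J. Amer. Math. Soc. \textbf{18} (2005).

\bibitem[Fon]{Fon} J.-M.~Fontaine, \emph{Formes diff\'erentielles et modules de Tate des vari\'et\'es ab\'eliennes sur les corps locaux}, Invent. Math. \textbf{65} (1982).

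\bibitem[GR]{GR} O.~Gabber and L.~Ramero, \emph{Almost ring theory}, Lecture Notes in Math. \textbf{1800}, Springer, 2003.

\bibitem[JM]{JM} M.~Jonsson and M.~Musta\c t\u a, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier \textbf{62} (2012).

\bibitem[JS]{JS} \emph{Report on the first Jane Street Math+AI Workshop}, arXiv:2612.50916.

\bibitem[KL]{KL} K.~Kedlaya and R.~Liu, \emph{Relative $p$-adic Hodge theory: foundations}, Ast\'erisque \textbf{371} (2015).

\bibitem[KK]{KK} H.~Knaf and F.-V.~Kuhlmann, \emph{Abhyankar places admit local uniformization in any characteristic}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{38} (2005).

\bibitem[Mae]{Mae} M.~Maex, \emph{The integral (log) cotangent complex of extensions of valued fields}, arXiv:2604.01992.

\bibitem[Mum]{Mum} D.~Mumford, \emph{Stability of projective varieties}, Enseign. Math. \textbf{23} (1977).

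\bibitem[OP]{OP} B.~Osserman and S.~Payne, \emph{Lifting tropical intersections}, Doc. Math. \textbf{18} (2013).

\bibitem[Sch]{Sch} A.~Scholl, \emph{Higher fields of norms and $(\phi,\Gamma)$-modules}, Doc. Math., Extra Volume (2006).

\bibitem[Sz]{Sz} P.~Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES \textbf{116} (2012).

\bibitem[Tem]{Tem} M.~Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, in Nonarchimedean and tropical geometry, Springer, 2016.

\bibitem[Win]{Win} J.-P.~Wintenberger, \emph{Le corps des normes de certaines extensions infinies de corps locaux; applications}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{16} (1983).

\bibitem[Xu]{Xu} C.~Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. \textbf{191} (2020).

\end{thebibliography}
\end{document}
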